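\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb, enumitem, fullpage, mathtools}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\alph*)}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sphere}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\trn}[1]{\|#1\|_{\mathrm{tr}}}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\id}{id}
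\DeclareMathOperator{\Div}{div}

\begin{document}

\title{Lipschitz rigidity for scalar curvature on Alexandrov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Alexandrov spaces, Jang's equation, Lipschitz maps, scalar curvature bound, smoothing}
\subjclass{Primary: 53C23, 53C24; Secondary: 53C21}

\begin{abstract}
We prove Llarull's rigidity theorem for compact oriented Alexandrov spaces without boundary, in all dimensions $n\geq 3$ and with no spin assumption. Scalar curvature is defined by the volumes of small balls and is bounded below only almost everywhere. The singular set may be dense and of codimension two. The lower bound on sectional curvature may fail along a closed set of codimension three, so that cone-like singularities are covered as well.

The proof replaces the space by smooth manifolds on which the scalar curvature bound survives in a spectral sense. To these we apply a degree theorem obtained from Jang's equation.
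\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main result}

Scalar curvature is visible in the volumes of small balls. A lower bound for it therefore makes sense without any smooth structure, and one would like to know which rigidity theorems remain true in that generality. The natural test is Llarull's theorem, whose spin assumption was recently removed by Wang, Wang, Xie and Zhu.

\begin{theorem}[\cite{Llarull}, {\cite[Theorem 1.1]{WWXZ}}]\label{thm:Llarull}
Let $(M,g)$ be a closed connected oriented Riemannian $n$-manifold with $\scal_g\geq n(n-1)$. Then every smooth $1$-Lipschitz map $M\to\sphere^n$ of non-zero degree is an isometry.
\end{theorem}

In the spin case, the regularity assumptions have been weakened in two ways. Cecchini, Hanke and Schick \cite{CHS} and Lee and Tam \cite{LT} allow Lipschitz maps and $W^{1,p}$-metrics with $p>n$; see also B\"ar \cite{Baer}. Other results allow a closed singular set, outside of which the metric is smooth. Isolated cone-like singularities were treated by Cecchini, Hanke, Schick and Sch\"onlinner \cite{CHSS} in even dimensions and by Sch\"onlinner \cite{Sch} in odd dimensions. For $L^\infty$-metrics we refer to \cite{CLZ,WX,WWX}.

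Gromov has proposed to extend the geometry of lower scalar curvature bounds much further, in particular to Alexandrov spaces \cite{Gro101,Gro4}. Such a space need not be a topological manifold and need not contain any smooth open set. The purpose of this article is to prove Llarull's theorem for them. We write $\vol$ for $n$-dimensional Hausdorff measure, and the dimension of a subset always means its Hausdorff dimension.

\begin{definition}
The \emph{scalar curvature} of an $n$-dimensional metric space $X$ at $x$ is
\[
\scal_X(x):=\liminf_{t\to0}\frac{6(n+2)}{t^2}\left(1-\frac{\vol B(x,t)}{\vol B_{\R^n}(0,t)}\right).
\]
\end{definition}

On a Riemannian manifold this is the usual scalar curvature.

\begin{definition}\label{def:space}
Let $n\geq3$. A compact metric space $X$ is a \emph{generalized Alexandrov space} of dimension $n$ if there are a closed set $S\subset X$ of dimension at most $n-3$ and a constant $v>0$ such that
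\begin{itemize}
\item $X\setminus S$ is connected and locally isometric to $n$-dimensional Alexandrov spaces without boundary, with curvature bounded below by constants that may depend on the point,
\item $vt^n\leq\vol B(x,t)\leq v^{-1}t^n$ for all $x\in X$ and $t\leq1$,
\item $\inf_{a\in\R}\|\varphi-a\|_{L^{2n/(n-2)}}\leq v^{-1}\|\nabla\varphi\|_{L^2}$ for all Lipschitz functions $\varphi$.
\end{itemize}
\end{definition}

Every compact Alexandrov space without boundary is an example, with $S=\emptyset$ (see \cite{BGP,KMS}). So is the metric completion of a connected manifold with cone-like singularities in the sense of \cite{CHSS,Sch}.

Let $X^{\mathrm{reg}}$ be the set of points of $X\setminus S$ near which $X$ is bi-Lipschitz to an open subset of $\R^n$. Its complement is closed and has dimension at most $n-2$ \cite{BGP}. An \emph{orientation} of $X$ is one of $X^{\mathrm{reg}}$. If $f$ is a Lipschitz map from $X$ to a closed connected oriented $n$-manifold, then the complement of $f(X\setminus X^{\mathrm{reg}})$ is connected. Over it, $f$ is a proper map of oriented manifolds, whose degree we call $\deg f$.

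\begin{maintheorem}
Let $X$ be an oriented generalized Alexandrov space of dimension $n\geq3$ with $\scal_X\geq n(n-1)$ almost everywhere. Let $f\colon X\to\sphere^n$ be a $1$-Lipschitz map of non-zero degree.

Then $f$ is an isometry.
\end{maintheorem}

As a consequence, the obstruction in Geroch's conjecture holds for Alexandrov spaces.

\begin{corollary}\label{cor:torus}
If a compact oriented Alexandrov space $X$ without boundary, of dimension $n\geq3$, has a Lipschitz map of non-zero degree to the $n$-torus, then $\operatorname{ess\,inf}\scal_X\leq0$.
\end{corollary}

The value of the lower sectional curvature bound plays no role, but its existence does. The double cover of $\sphere^n$ branched along $\sphere^{n-2}$ satisfies all hypotheses except that $\dim S=n-2$. For $1$-Lipschitz maps, the Main Theorem removes the spin assumption from the results of \cite{CHSS,Sch} on cone-like singularities. We do not treat area non-increasing maps. Without a spin structure, that problem is open even for smooth manifolds \cite{WWXZ}.

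Section~\ref{sec:degree} contains a sharp degree theorem for incomplete smooth manifolds. We deduce it from the cube inequality of Bi and Zhu \cite{BZ} by repeated use of the Schoen--Yau identity for Jang's equation \cite{SY}. The passage to a cone follows \cite{WWXZ}, the potentials are modelled on those for Callias operators \cite{CZ}, and the conformal blow-up is in the spirit of \cite{CLZ,BW,BZ}.

The main work is to replace $X$ by smooth manifolds. In Section~\ref{sec:local} we show that, where $X$ is almost Euclidean, the volume deficit of balls controls the metric tensor \emph{linearly} in suitable distance charts. Averaged volume deficits of Alexandrov spaces were previously studied by Kapovitch, Lytchak and Petrunin \cite{KLP}. Because of the linear bound, the nonlinear errors made in smoothing are a small fraction of the scalar curvature itself. Sharp edges are rounded off separately, using isothermal coordinates. Section~\ref{sec:smoothing} glues these constructions, and Section~\ref{sec:proof} proves the Main Theorem.

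\section{A degree theorem for incomplete manifolds}\label{sec:degree}

We write $|\cdot|$ for the Hilbert--Schmidt norm and $\trn{\cdot}$ for the trace norm of a linear map. For $n\geq3$ put
\[
\Phi(t):=n-1+\max\{(\sqrt n\,t-1)^2,3\},\qquad \alpha:=\tfrac1{n-1}.
\]
Then $\Phi<n(n-1)$ on $[0,\sqrt n)$ and $\Phi(\sqrt n)=n(n-1)$. Near $\sqrt n$, the function $\Phi$ is smooth with positive derivative. The goal of this section is the following statement.

\begin{proposition}\label{prop:degree}
Let $(Y,g)$ be an oriented Riemannian $n$-manifold and let $b>0$. Suppose that $G\geq1$ is a smooth function such that $\Delta G\leq\frac b{10}G$ and $G^{2+2\alpha}g$ is complete. Let $f\colon Y\to\sphere^n$ be smooth and constant outside a compact set, and assume
\[
\int_Y\tfrac1n|\nabla\psi|^2+\big(\scal_g-\Phi(|df|)-b\big)\psi^2\geq0\qquad\text{for all }\psi\in C_c^\infty(Y).
\]
Then $\deg f=0$.
\end{proposition}

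Set $\mathcal S(g,\phi):=\scal_g+2\Delta\phi-|\nabla\phi|^2$. We use the following consequence of \cite[Theorem B]{BZ}, obtained there by taking the base to be a point and $\lambda=-1$.

\begin{theorem}[Bi--Zhu]\label{thm:cube}
Let $(P,g)$ be a compact oriented Riemannian $d$-manifold with boundary and let $F\colon(P,\partial P)\to([-1,1]^d,\partial[-1,1]^d)$ be smooth of non-zero degree. Let $d_a$ be the distance between $\{F_a=1\}$ and $\{F_a=-1\}$. If $\mathcal S(g,\phi)\geq\sigma$ for a smooth $\phi$ and a constant $\sigma$, then $\sigma\leq8\pi^2\sum_ad_a^{-2}$.
\end{theorem}

\subsection{Jang's equation}

\begin{lemma}\label{lem:Jang}
Let $(N,g)$ be a closed Riemannian $d$-manifold, $\phi,\beta\in C^\infty(N)$ and $\tau>0$. There is a smooth solution of
\[
\Div\xi-\xi(\phi)=\beta+\tau u,\qquad \xi:=w\nabla u,\quad w:=(1+|\nabla u|^2)^{-1/2}.
\]
\begin{enumerate}
\item For $g':=g+du^2$ and $\phi':=\phi-\log w$, we have $g'^{-1}=g^{-1}-\xi\otimes\xi$ and
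\[
\mathcal S(g',\phi')\geq\mathcal S(g,\phi)+(\beta+\tau u)^2+2\xi(\beta).
\]
\item If $\varrho$ is small in terms of $g$ and $\phi$, then $\pm\tau u(x)\leq(d+1)/\varrho-\inf_{B(x,\varrho)}(\pm\beta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We follow \cite{SY}. The graph of $u$ in $N\times\R$ has metric $g'$, unit normal $\nu=\xi-w\partial_t$ and weighted mean curvature $H=\Div\xi-\xi(\phi)$. Let $A$ be its second fundamental form and $\Ric_\phi=\Ric+\nabla^2\phi$. The Gauss equation and the Jacobi equation for vertical translation read
\begin{gather*}
\mathcal S(g',\phi)=\mathcal S(g,\phi)-2\Ric_\phi(\nu,\nu)-|A|^2+H^2,\\
-\Delta'w+g'(\nabla'\phi,\nabla'w)=\big(|A|^2+\Ric_\phi(\nu,\nu)+\xi(H)\big)w.
\end{gather*}
Together they give $\mathcal S(g',\phi')=\mathcal S(g,\phi)+|A|^2+|\nabla'\log w|^2+H^2+2\xi(H)$. Since $\xi(u)\geq0$, this proves (a).

For existence, apply the continuity method to $t\beta$, $t\in[0,1]$. The maximum principle bounds $\tau|u|$. At a minimum of $w$, the Jacobi equation bounds $\tau w|\nabla u|^2$, and hence $\sup|\nabla u|$. Higher estimates are then standard, and the linearization is invertible because $\tau>0$.

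For (b), let $\bar u=-(\varrho^2-\dist(x,\cdot)^2)^{1/2}$. Its graph has weighted mean curvature at most $(d+1)/\varrho$ and is vertical over $\partial B(x,\varrho)$. Thus $u-\bar u$ has an interior maximum $x'$, where $\beta+\tau u\leq(d+1)/\varrho$. Moreover $u(x)\leq u(x')$. The other sign is symmetric.
\end{proof}

\begin{proposition}\label{prop:Callias}
Let $(N,g)$ be an oriented Riemannian $d$-manifold, possibly incomplete. Let $h\colon N\to\R^d$ be smooth and proper with $|dh|=o(|h|^2)$ at infinity. Suppose there are $\theta\in(0,1)$ and a continuous $W>0$ such that
\[
\int_N4|\nabla\psi|^2+\big(\scal_g+\theta|h|^2-2\trn{dh}-W\big)\psi^2\geq0\qquad\text{for all }\psi\in C_c^\infty(N).
\]
Then $\deg h=0$.
\end{proposition}

\begin{proof}
Use $W$ to smooth the potential, take a positive supersolution $\psi$ \cite{FCS}, and put $\phi=-2\log\psi$. Then $\mathcal S(g,\phi)+\theta|h|^2-2\trn{dh}>0$. Since $h$ is proper, after increasing $\theta$ this is at least a constant $\sigma>0$.

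Let $A\geq1$ bound $|dh|$ on $\{|h|_\infty\leq2L\}$, with $A=o(L^2)$ as $L\to\infty$. On $\{|h|_\infty<\pi L/2\}$ put $\tilde h_a:=L\tan(h_a/L)$. Then $|\tilde h|\geq|h|$ and $\trn{d\tilde h}\leq\trn{dh}+AL^{-2}|\tilde h|^2$. Increasing $\theta<1$ again, we fix $L$ such that $L^2>6(d+1)A$ and
\begin{equation}\label{eq:tan}
\mathcal S(g,\phi)+\theta|\tilde h|^2-2\trn{d\tilde h}\geq\sigma.
\end{equation}
Embed a neighborhood of $\{|h|_\infty\leq2L\}$ in a closed manifold and extend $g$, $\phi$ and $h$ smoothly. Fix $\tau>0$.

Starting from $(g_0,\phi_0)=(g,\phi)$, we apply Lemma~\ref{lem:Jang} $d$ times and obtain $u_a,\xi_a,g_a,\phi_a$. At step $a$ we choose a small $s_a>0$, put $t_a=\pi L/2-s_a$, and take for $\beta$ a smooth non-decreasing function of $h_a$ that equals $\tilde h_a$ where $|h_a|\leq t_a$. Consider $x\in N$ with $|h(x)|_\infty\leq\pi L/2$ and $h_a(x)=\pm t_a$. As $g_{a-1}\geq g$, we have $\pm\beta\geq L^2/(3s_a)$ on the $g_{a-1}$-ball of radius $s_a/A$ about $x$. By Lemma~\ref{lem:Jang}(b), for small $s_a$ the function $U_a:=-\tau u_a$ satisfies $\pm U_a(x)\geq1$.

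On the compact set $P_0:=\{x\in N:|h_a|\leq t_a\text{ for all }a\}$, the map $U=(U_1,\dots,U_d)$ therefore has degree $\deg h$ over the open unit ball. Since $\sum\xi_a\otimes\xi_a\leq g^{-1}$, we have $|\sum\xi_a(\tilde h_a)|\leq\trn{d\tilde h}$. Lemma~\ref{lem:Jang}(a) and \eqref{eq:tan} give, on $P_0$,
\[
\mathcal S(g_d,\phi_d)\geq\mathcal S(g,\phi)+|\tilde h-U|^2-2\trn{d\tilde h}\geq\sigma-\frac{|U|^2}{1-\theta}.
\]
Choose $\eps_1<1/2$, independent of $\tau$, such that this is at least $\sigma/2$ where $|U|\leq2\eps_1$. Let $\eps\in[\eps_1,2\eps_1]$ be a regular value of $|U|$ and $P=P_0\cap\{|U|\leq\eps\}$. Put $F_a=\chi(\sqrt d\,U_a/\eps)$, where $\chi$ is smooth, odd, strictly increasing on $[-1,1]$ and equal to $1$ on $[1,\infty)$. Since $|dU_a|_{g_d}\leq\tau$, we have $d_a\geq2\eps_1/(\tau\sqrt d)$. If $\deg h\neq0$, Theorem~\ref{thm:cube} on a component of $P$ gives a contradiction for small $\tau$.
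\end{proof}

\subsection{Passing to a cone}

\begin{proof}[Proof of Proposition~\ref{prop:degree}]
Let $f=e_0$ outside the compact set $Q$. Put $\Gamma=|\nabla\log G|$ and $H=\sqrt n\,|df|\geq\trn{df}$. The supersolution $\sqrt G$ yields the Hardy inequality
\begin{equation}\label{eq:Hardy}
\int_Y4|\nabla\psi|^2\geq\int_Y\big(\Gamma^2-\tfrac b5\big)\psi^2.
\end{equation}
By completeness there is a smooth proper $\varrho_0\geq0$ on $Y$ with $|\nabla\varrho_0|\leq G^{1+\alpha}$. On $(Y\times\R,g+ds^2)$ set $\varrho=\varrho_0+\log(1+e^{-s})$ and $u=s+\alpha\log G$. For small $\eta>0$ define
\[
N=\{\eta^2\varrho<1\},\qquad\Theta=(1-\eta^2\varrho)^{-2},\qquad h=e^sf+\eta(1+e^{-s})G\,\Theta\,e_0.
\]
We will apply Proposition~\ref{prop:Callias} to $h\colon N\to\R^{n+1}$ and $\hat g=e^{2u}(g+ds^2)$.

The projection of $N$ to $Y$ is precompact and $s$ is bounded below on $N$. The second summand of $h$ is bounded on $Q\times[0,\infty)$, the first is bounded for $s\leq0$, and both are positive multiples of $e_0$ over $Y\setminus Q$. Hence $h$ is proper, and $|dh|_{\hat g}=O(\Theta^{3/2})=o(|h|^2)$. A large multiple of $-e_0$ has preimages only in $Q\times[0,\infty)$, where the second summand can be deformed to zero. Thus $\deg h=\pm\deg f$.

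Evaluated on $e^{-(n-1)u/2}\psi$, the quadratic form of Proposition~\ref{prop:Callias} for $\hat g$, without $W$, equals
\begin{equation}\label{eq:form}
\int4|\nabla\psi|^2+\big(\scal_g-2\Delta u-(n-1)|\nabla u|^2+\mathcal V\big)\psi^2,\qquad\mathcal V:=\theta e^{2u}|h|^2-2e^u\trn{dh}.
\end{equation}
Here everything refers to the product metric. We have $-2\Delta u-(n-1)|\nabla u|^2\geq\alpha\Gamma^2-(n-1)-\frac b{10}$. By the hypothesis and \eqref{eq:Hardy} on each slice, \eqref{eq:form} is at least
\begin{equation}\label{eq:form2}
\int4(\partial_s\psi)^2+\Big(\max\{(H-1)^2,3\}+\big(1+\tfrac1{2n}\big)\Gamma^2+\tfrac b2+\mathcal V\Big)\psi^2.
\end{equation}
Put $E=e^{2s}G^\alpha$ and $B=\eta(1+e^s)G^{1+\alpha}\Theta$. As $|\nabla\log\Theta|\leq4\eta B$,
\[
\mathcal V\geq\theta E^2-2(1+H)E+(\theta-8\eta)B^2-2B\sqrt{1+\Gamma^2}-2BE\,1_Q.
\]
We choose $\theta$ close to $1$, then $s_0$ large, then $\eta$ small. Over $Y\setminus Q$ we have $H=0$, and on $Q\times(-\infty,-s_0]$ the function $E$ is small. In both regions, completing squares gives $\mathcal V\geq-3-(1+\frac1{2n})\Gamma^2$.

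On $Q\times[-s_0,\infty)$ we have $B=O(\eta(1+\sqrt E))$, so $\mathcal V\geq\theta^2E^2-2(1+H)E-\frac b8$. Let $\kappa=(1+H)/\theta-2$, so that $\kappa^2\leq(H-1)^2+\frac b8$. Over $Q$ put $A=\lambda(s)(\theta E-\kappa)$, where $\lambda$ rises from $0$ to $1$ on $[-s_0,-s_0/2]$ with $|\lambda'|\leq4/s_0$. Where $\lambda=1$,
\[
A^2-2\partial_sA=\theta^2E^2-2(1+H)E+\kappa^2.
\]
On $[-s_0,-s_0/2]$ both $E$ and $\lambda'$ are small. Hence $\mathcal V\geq A^2-2\partial_sA-(H-1)^2-\frac{3b}8$ on $Q\times[-s_0,\infty)$. Finally,
\[
\int4(\partial_s\psi)^2+(A^2-2\partial_sA)\psi^2\,ds=\int(2\partial_s\psi+A\psi)^2\,ds\geq0.
\]
So \eqref{eq:form2} is at least $\frac b8\int\psi^2$, and Proposition~\ref{prop:Callias} applies with $W=\frac b8e^{-2u}$.
\end{proof}

\section{Local structure of Alexandrov spaces}\label{sec:local}

We use the standard theory freely: comparison, strainers, volume comparison and volume convergence \cite{BGP}, the almost everywhere Riemannian structure \cite{OS}, and Laplacian comparison \cite{KS}.

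\begin{setup}\label{setup}
Let $X$, $S$ and $v$ be as in Definition~\ref{def:space}. Constants $c,C>0$ depend only on $n$, $v$ and the indicated parameters. So do the bounded non-decreasing functions denoted by $\Psi$, which satisfy $\Psi(t)\to0$ as $t\to0$.
\begin{itemize}
\item We fix a $1$-Lipschitz function $\ell\colon X\setminus S\to(0,1]$ such that $B(x,\ell(x))$ is isometric to a ball in an Alexandrov space without boundary of curvature $\geq-\ell(x)^{-2}$.
\item A \emph{model} is a product $M=\R^{n-2}\times\Sigma$ with $\vol B(o,t)\geq vt^n$ for all $o$ and $t$, where $\Sigma$ is a complete Alexandrov surface of curvature $\geq0$ without boundary.
\item Given a closed set $Z\supset S$, put $X^\circ=X\setminus Z$. A \emph{scale function} is a function $r\colon X^\circ\to(0,\infty)$ such that $\sqrt r$ is $1$-Lipschitz and $\sqrt r\leq\dist(\cdot,Z)$. There is one below every positive continuous function.
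\item Let $X_x=(r(x)^{-1}X,x)$. Using the pointed Gromov--Hausdorff distance, set
\[
\eps(x)=d_{GH}(X_x,\text{models})+\tfrac{\sqrt{r(x)}}{\ell(x)},\qquad
\delta(x)=d_{GH}(X_x,\R^n)+\tfrac{\sqrt{r(x)}}{\ell(x)},\qquad k=\tfrac{r^2}{\ell^2}.
\]
\item To work \emph{at scale one near $x$} means to divide all distances by $r(x)$. Then $B_R$ denotes $B(x,R)$, and $\eps,\delta,k$ are evaluated at $x$. On $B_R$ the curvature is $\geq-k$ and the scale function is $1+O(R\eps)$.
\end{itemize}
\end{setup}

\begin{lemma}\label{lem:Z}
For each $\eps_0>0$ there is a closed set $Z\supset S$ of dimension at most $n-3$ such that $\eps\leq\eps_0$ on $X^\circ$ for all scale functions below some positive continuous function.
\end{lemma}

\begin{proof}
Let $X^\circ$ be the set of $(n-2,\eps')$-strained points of $X\setminus S$. It is open, and its complement has dimension at most $n-3$ \cite[\S10]{BGP}. Consider rescalings at such points for which $\eps'\to0$ and the scale is small compared to $\ell$ and to the length of the strainer. Every limit is non-collapsed, has curvature $\geq0$, splits off $\R^{n-2}$, and has no boundary \cite{Kap}. So it is a model. The claim follows for small $\eps'$.
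\end{proof}

\subsection{Volume deficit and distance charts}

Fix a smooth $\vartheta\geq0$ on $[0,\infty)$ with $\vartheta'<0$ on $[0,1)$, $\vartheta=0$ on $[1,\infty)$ and $\int_{\R^n}\vartheta(|w|^2)\,dw=1$. Set
\[
V(x,t)=t^{-n}\int_X\vartheta\big(d(x,\cdot)^2/t^2\big),\qquad c_\vartheta=\frac1{6n}\int_{\R^n}|w|^2\vartheta(|w|^2)\,dw.
\]
Integrating over the radius shows $\liminf_{t\to0}(1-V(x,t))/(c_\vartheta t^2)\geq\scal_X(x)$. By volume comparison, $V(x,0^+)\leq1$ and $V(x,t')\leq V(x,t)+C(t'/\ell)^2$ for $t\leq t'\leq\ell/2$. We split the deficit $1-V$ into a locally bounded part and a non-negative part:
\[
\sigma(x)=\min\Big\{n(n-1),\inf_{t\leq2r(x)}\frac{1-V(x,t)}{c_\vartheta t^2}\Big\},\qquad
P(x)=\big(1-V(x,\tfrac12r(x))-C_0k(x)\big)_+.
\]
Then $\sigma\geq-C\ell^{-2}$. If $C_0$ is large, the almost monotonicity of $V$ gives
\begin{equation}\label{eq:split}
1-V(x,t)\geq c_\vartheta t^2\sigma(x)+P(x)\qquad\text{for }\tfrac12r(x)\leq t\leq2r(x).
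\end{equation}
At scale one near $x$, put $D_R=k+\int_{B_R}P$. For fixed $R$ we have $D_R\leq\Psi(\delta)$.

For almost all triples of points, the tangent cones are Euclidean and the connecting geodesics are unique. For these we define the \emph{excess}
\[
e(y;p,q)=|\log_yp-\log_yq|^2-d(p,q)^2.
\]
By hinge comparison, $e\geq-C(R)k$ on $B_R$.

\begin{lemma}\label{lem:excess}
Let $R\geq1$. If $\delta(x)$ is small in terms of $R$, then at scale one near $x$
\[
\int_{B_R\times B_R\times B_R}|e|\leq C(R)\,D_{R+2}.
\]
\end{lemma}

\begin{proof}
Let $f_p=\frac12d(p,\cdot)^2$, so that $\nabla f_p(y)=-\log_yp$. The distribution $\mu_p=(n+Ck)\vol-\Delta f_p$ is a non-negative measure on $B(p,1)$. Integration by parts gives
\[
\int\vartheta\big(d(p,\cdot)^2/t^2\big)\,d\mu_p=-t^{n+1}\partial_tV(p,t)+O(k).
\]
Integrating over $t\in[\frac15,\frac25]$, we get
\begin{equation}\label{eq:mu}
\mu_p\big(B(p,\tfrac1{10})\big)\leq C(k+P(p)).
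\end{equation}

We first treat small triangles. Let $o$ be a point with Euclidean tangent cone and let $\nu$ be the probability measure with density proportional to $\vartheta(400\,d(o,\cdot)^2)$. Put $F=\int f_p\,d\nu(p)$ and $J=\int|\nabla f_o|^2d\nu$. Comparison at $o$ gives $\iint d^2\,d\nu\,d\nu\leq2J+Ck$. Therefore
\[
\iiint e\,d\nu^3=\iint d^2\,d\nu\,d\nu-2\int|\nabla F|^2d\nu\leq4J-4\int\langle\nabla F,\nabla f_o\rangle\,d\nu+Ck.
\]
We have $\nabla f_o\,d\nu=-\nabla\varphi\,d\!\vol$ for a radial function $0\leq\varphi\leq C$ that vanishes outside $B(o,\frac1{20})$. Hence
\[
\int\langle\nabla f_p,\nabla f_o\rangle\,d\nu=(n+Ck)\int\varphi-\int\varphi\,d\mu_p\geq J-\int\varphi\,d\mu_p,
\]
where the inequality follows from the same identity for $p=o$. With \eqref{eq:mu} and $e\geq-Ck$, we obtain
\begin{equation}\label{eq:small}
\int_{B(o,1/40)^3}|e|\leq C\Big(k+\int_{B(o,1/20)}P\Big).
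\end{equation}

Now let $m$ be the midpoint of $p$ and $q$. The triangle inequality in the tangent cone at $y$ and the relation $\log_mp=-\log_mq$ give
\begin{align*}
e(y;p,q)&\leq2e(y;p,m)+2e(y;m,q),\\
e(p;y,q)&=2e(p;y,m)+e(m;y,p)+e(m;y,q).
\end{align*}
So the sum of the three excesses of a triangle is at most twice the sum of the six excesses of its two halves. Bisect the longest side. Since $\delta$ is small, in each half the sum of the squared side lengths is at most $\frac56$ of the original one, plus $\Psi(\delta)$. After $C(R)$ steps, all triangles lie in $B_{R+1}$ and have diameter at most $\frac1{100}$. By comparison, the map $q\mapsto m$ shrinks distances by at most a bounded factor. Each step therefore pushes the measure on triples forward to at most $C$ times itself. Summing \eqref{eq:small} over a net of points $o$ finishes the proof.
\end{proof}

Let $\mathcal L\gamma=\partial_a\partial_b\gamma_{ab}-\Delta\tr\gamma$ be the linearized scalar curvature on $\R^n$. Put $\bar\vartheta(s)=\int_s^\infty\vartheta$ and define a radial measure $\lambda_0$ by
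\[
\int\varphi\,d\lambda_0=\frac1{4c_\vartheta}\int_0^1\!\!\int_{\R^n}t^2\,\bar\vartheta(|w|^2)\,\varphi(tw)\,dw\,dt.
\]
It is a probability measure. Fix a smooth radial probability density $\rho_0$ that is positive exactly on the open unit ball, and let $\rho=\rho_0*\lambda_0$.

\begin{lemma}\label{lem:chart}
If $\delta(x)$ is small, then at scale one near $x$ there is a $(1+\Psi(\delta))$-bi-Lipschitz map $u=u_x$ from $B_{100}$ onto an open subset of $\R^n$, with $u(x)=0$ and the following properties.
\begin{enumerate}
\item The metric tensor $I+\gamma$ of $X$ in this chart satisfies $|\gamma|\leq\Psi(\delta)$ and $\int|\gamma|\leq CD_{102}$.
\item $\iint\big||u(y)-u(y')|^2-d(y,y')^2\big|\leq CD_{102}$.
\item On $\{|z|\leq10\}$ we have $\rho_0*\big(1-V(u^{-1}(\cdot),1)\big)\leq c_\vartheta\,\mathcal L(\rho*\gamma)+\Psi(\delta)D_{102}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:excess} and Chebyshev's inequality, there are points $p_0,\dots,p_n$, close to the vertices of a standard simplex at $x$, with
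\[
\int_{B_{100}}|e(y;p_i,p_j)|\,dy+\iint_{B_{100}^2}|e(y;p_i,y')|\,dy\,dy'\leq CD_{102}.
\]
Let $w_i=f_{p_0}-f_{p_i}$. By the definition of $e$,
\begin{align*}
w_i(y')-w_i(y)&=\langle\nabla w_i(y),\log_yy'\rangle+\tfrac12\big(e(y;p_i,y')-e(y;p_0,y')\big),\\
\langle\nabla w_i,\nabla w_j\rangle(y)&=\Gamma_{ij}+\tfrac12\big(e(y;p_0,p_i)+e(y;p_0,p_j)-e(y;p_i,p_j)\big),
\end{align*}
where $\Gamma_{ij}=\frac12(d(p_0,p_i)^2+d(p_0,p_j)^2-d(p_i,p_j)^2)$ is uniformly positive definite.

We also have $|e(y;p,q)|\leq\Psi(\delta)\,d(y,q)$. This is trivial if $p$ is close to $y$. Otherwise $p$ has an almost opposite point as seen from $y$, so the angle at $y$ is close to the comparison angle \cite[\S5]{BGP}. The two identities now show that $u=\Gamma^{-1/2}(w-w(x))$ is $(1+\Psi(\delta))$-bi-Lipschitz and satisfies (a) and (b). Its image is open since $B_{100}$ is a manifold \cite[\S9]{BGP}.

For (c), we bound distances from above by the lengths of straight segments. For almost all $z$,
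\[
V(u^{-1}(z),1)\geq\int\vartheta\Big(|w|^2+\int_0^1\gamma_{z+tw}(w,w)\,dt\Big)\sqrt{\det(I+\gamma_{z+w})}\,dw.
\]
Expand the right side in $\gamma$. The constant term is $1$. After convolution with $\rho_0$, the remainder is at most $C\int|\gamma|^2\leq\Psi(\delta)D_{102}$. The linear term is
\[
\int\!\!\int_0^1\Big(\vartheta'(|w|^2)\,\gamma_{z+tw}(w,w)+\tfrac12\vartheta(|w|^2)\tr\gamma_{z+w}\Big)dt\,dw.
\]
As functions of $w$, we have $\vartheta'w_aw_b=-\frac14\partial_a\partial_b\bar\vartheta-\frac12\delta_{ab}\vartheta$ and $\vartheta w=-\frac12\nabla\bar\vartheta$. Moreover $\tr\gamma_{z+w}-\int_0^1\tr\gamma_{z+tw}\,dt=\int_0^1t\,w\cdot\nabla\tr\gamma_{z+tw}\,dt$. Integrating by parts in $w$ shows that the linear term equals $-c_\vartheta\,\lambda_0*\mathcal L\gamma$ as a distribution. This proves (c).
\end{proof}

We will compare charts by means of an elementary fact.

\begin{lemma}\label{lem:rigid}
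Let $\Theta$ be a measurable map from the Euclidean ball $B(0,50)$ to $\R^n$ that changes distances by at most a small constant. If $\iint\big||\Theta z-\Theta z'|^2-|z-z'|^2\big|\leq D$, then $\|A\Theta-\id\|_{L^1}\leq CD$ for some Euclidean isometry $A$.
\end{lemma}

\begin{proof}
Assume that $\Theta$ has mean zero. Subtracting the means in $z$ and in $z'$ gives $\iint|\langle\Theta z,\Theta z'\rangle-\langle z,z'\rangle|\leq2D$. Integrating against $z'$, we get $\|L\Theta-\id\|_{L^1}\leq CD$ for a matrix $L$ close to an orthogonal one. Substituting back shows $|LL^{\mathsf T}-I|\leq CD$.
\end{proof}

\subsection{Canonical smoothing of the models}

\begin{lemma}\label{lem:model}
Every model $M$ has a smooth structure and a complete smooth metric $\tilde g_M$, with $\scal_{\tilde g_M}\geq0$ and injectivity radius at least $10$, such that the following holds.
\begin{enumerate}
\item Isometries between models are smooth isometries of these metrics. For $M=\R^n$, the metric $\tilde g_M$ is the given one.
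\item Every sequence of pointed models has a subsequence along which, in suitable global charts, the distances converge locally uniformly and the metrics $\tilde g$ converge smoothly to those of a model. The convergence is also pointed Gromov--Hausdorff convergence.
\end{enumerate}
\end{lemma}

\begin{proof}
By the volume bound, $\Sigma$ is a plane whose curvature measure $\omega$ has mass at most $2\pi(1-c)$. By theorems of Reshetnyak and Huber \cite{Res,Huber}, $\Sigma=(\C,e^{2w}|dz|^2)$ with
\[
w(z)=a-\frac1{2\pi}\int\big(\log|z-\zeta|-N(\zeta)\big)\,d\omega(\zeta),\qquad a\in\R.
\]
Here $N=\beta*\log|\cdot|$, and $\beta$ is a fixed smooth radial probability density supported in the unit disc with $\beta(0)>0$. Let $\beta_\lambda$ be its rescaling to radius $\lambda$. Define $\lambda(z)>0$ by
\begin{equation}\label{eq:lambda}
\log\lambda+(w*\beta_\lambda)(z)=0.
\end{equation}
The derivative $\theta$ of the left side with respect to $\log\lambda$ lies in $[c,1]$. So $\lambda$ is well defined and smooth, and $|\nabla\lambda|\leq C$. We give $\Sigma$ the metric $\lambda^{-2}|dz|^2$ and $M$ the product metric. Applying the Laplacian to \eqref{eq:lambda}, we find for the Gauss curvature $\tilde K=\lambda^2\Delta\log\lambda$, with $q=(z-\zeta)/\lambda$,
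\begin{equation}\label{eq:K}
\theta\tilde K(z)=\int\beta(q)\,\Big|\frac q{|q|}-|q|\nabla\lambda\Big|^2d\omega(\zeta)\geq c\,\omega\big(\{|\zeta-z|\leq c\lambda\}\big).
\end{equation}

If $\Sigma$ is flat, nothing has changed. Otherwise $\Sigma$ contains no line, so isometries preserve the splitting. Isometries of the surfaces are conformal \cite[Theorem 7.6]{Tro}, hence similarities of $\C$, and \eqref{eq:lambda} is invariant under these. This proves (a).

For (b), normalize the base point to be $0$ and $\lambda(0)=1$. Then $a=0$ and $w\geq-(1-c)\log(1+|z|)-C$, so metric balls lie in uniformly bounded discs. The integrand defining $w$ tends to zero as $\zeta\to\infty$. Along a subsequence the measures $\omega$ converge vaguely. Then $\lambda$ converges smoothly, and the distances converge by Reshetnyak's theorem \cite[Theorem 7.3.1]{Res}.

By (b), the injectivity radius has a uniform lower bound. To make it at least $10$, we apply the construction to a fixed small multiple of $M$ and scale back. We suppress this factor below.
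\end{proof}

For a pointed model $(M,o)$, let $\omega_t$ be the curvature of the ball of radius $t$ in $\Sigma$ about the projection of $o$.

\begin{lemma}\label{lem:model2}
There is $R_0\geq100$ such that the following holds with $R_1=20R_0$.
\begin{enumerate}
\item $\omega_t\leq C(t)\int_{B(o,C(t))}\scal_{\tilde g_M}$ for all $t$.
\item If $\omega_{R_0}$ is small, there is a smooth chart $z$ on $B(o,100)$, centered at $o$, in which the distance of $M$ differs from the Euclidean one by at most $C\omega_{R_0}$. In this chart $\vol=J\,dz$ with $J\geq1$ and $\int(J-1)\leq C\omega_{R_0}$, and $\|\tilde g_M-I\|_{C^j}\leq C(j)\omega_{R_0}$.
\item $1-V(o,\frac12)\leq C\omega_{R_0}$.
\item If $(M,o)$ is close enough to $\R^n$, then $\omega_{R_0}\leq C\int_{B(o,R_1)}(1-V(\cdot,\frac12))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Normalize as above. By compactness, metric balls and Euclidean discs about $0$ contain each other with controlled radii. So (a) follows from \eqref{eq:K}.

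For (b), take a very large disc $\mathbb D$ about $0$, and $R_0$ such that the $R_0$-ball contains it. Write $w=w_0+w_1$ with
\[
w_1(z)=\frac1{2\pi}\int_{\mathbb D}\log\frac{\operatorname{diam}\mathbb D}{|z-\zeta|}\,d\omega(\zeta)\geq0\qquad(z\in\mathbb D).
\]
The function $w_0$ is harmonic on $\mathbb D$ and small on the region we need. So $e^{2w_0}|dz|^2$ is flat and has a Euclidean chart there. Relative to this flat metric, the conformal factors of the two metrics are $e^{2w_1}$ and $e^{2w_1*\beta_\lambda}$. All derivatives of $w_1*\beta_\lambda$ are $O(\omega_{R_0})$. By Jensen's inequality, so are the integrals of $e^{2w_1}-1$ over discs and over segments. This gives (b). Part (c) follows from (b) if $\omega_{R_0}$ is small and is trivial otherwise.

For (d), consider triangles in $\Sigma$ whose vertices lie within distance $1$ of those of an almost equilateral triangle with circumradius $10R_0$ about the base point. They enclose the $R_0$-ball. By Gauss--Bonnet, $\omega_{R_0}$ is at most the angle sum minus $\pi$, which is at most $C$ times the sum of the three excesses. Excesses in $M$ equal those of the projections to $\Sigma$. Now apply Lemma~\ref{lem:excess} to $M$, with $r=1$ and $k=0$.
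\end{proof}

From now on, at scale one near $x$, we write $m(x)=\int_{B_{R_1}}P$ and $D=D_{R_1}=k+m(x)$.

\section{Smoothing with a lower scalar curvature bound}\label{sec:smoothing}

In this section we prove the following approximation theorem.

\begin{theorem}\label{thm:smoothing}
Let $X$ be an oriented generalized Alexandrov space with $\scal_X\geq n(n-1)$ almost everywhere. There is a constant $C_X$ with the following property. For every Lipschitz map $f\colon X\to\sphere^n$ of non-zero degree, there are smooth Riemannian $n$-manifolds $(Y_j,g_j)$, smooth maps $f_j\colon Y_j\to\sphere^n$ and functions $E_j\geq0$ with $\|E_j\|_{L^n}\to0$, such that:
\begin{enumerate}
\item $\int\frac1{4n}|\nabla\psi|^2+(\scal_{g_j}-n(n-1)+E_j)\psi^2\geq0$ for all $\psi\in C_c^\infty(Y_j)$.
\item $\vol Y_j\leq C_X$, and $\inf_a\|\psi-a\|_{L^{2n/(n-2)}}\leq C_X\|\nabla\psi\|_{L^2}$ for all $\psi\in C_c^\infty(Y_j)$.
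\item $|df_j|$ is uniformly bounded, and $\int_{Y_j}F(|df_j|)\to\int_XF(|df|)$ for all continuous $F$.
\item There is $p\in\sphere^n$ such that $f_j$ omits a neighborhood of $p$ outside a compact set and has non-zero degree over $p$ on some orientable component of $Y_j$.
\item For every $b>0$ there is a smooth proper function $G\geq1$ on $Y_j$ such that $\Delta G\leq bG$ and $G^{2+2\alpha}g_j$ is complete.
\end{enumerate}
\end{theorem}

We will choose $\delta_0$ small, then $T$ large, then $\eps_0$ small, all in terms of $n$ and $v$. We then take $Z$ from Lemma~\ref{lem:Z} and consider scale functions with $\eps\leq\eps_0$.

\subsection{The underlying manifold}

\begin{lemma}\label{lem:Y}
There are a smooth Riemannian $n$-manifold $(Y,\tilde g)$ and a proper, locally Lipschitz map $\iota\colon X^\circ\to Y$ such that the balls $B(\iota x,r(x)/10)$ cover $Y$ and the following holds. Consider any sequence of such data, with $n$ and $v$ fixed, and of points $x$ with $\eps(x)\to0$. Along a subsequence, at scale one near $x$,
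\begin{itemize}
\item $(X,x)$ converges to a model $M$ and $(Y,\tilde g,\iota x)$ converges smoothly to $(M,\tilde g_M)$,
\item $\iota$ converges to the identity, and $\iota$-preimages of bounded sets stay bounded.
\end{itemize}
\end{lemma}

\begin{proof}
This is a gluing argument of Reifenberg type; compare \cite[Appendix 1]{CC} and \cite{FMN}. Let $\tau>0$ be small. If $\{q_i\}$ is a $\tau/2$-separated and $2\tau$-dense subset of a model, and $\tilde d$ is the distance of $\tilde g_M$, put
\[
F\colon M\to\ell^2,\qquad F(z)=\big(\vartheta(\tilde d(z,q_i)^2)\big)_i.
\]
Net points at distance about $\frac12$ from $z$ show that $F$ is an immersion. Net points close to $z$ separate it from points that are not nearby. By Lemma~\ref{lem:model}(b), $F$ is an embedding with uniformly bounded derivatives and a tubular neighborhood of uniform size.

Choose a maximal set $\{q_i\}\subset X^\circ$ with $d(q_i,q_j)\geq\tau\min\{r(q_i),r(q_j)\}$ for $i\neq j$. For each $j$, choose a $C\eps(q_j)$-approximation $\phi_j$ from $X_{q_j}$ to a model $M_j$. The points $\phi_j(q_i)$ define a map $F_j$ as above on the $\tilde d$-ball of radius $10$ about $\phi_j(q_j)$. All $F_j$ map to the same space $\ell^2$. Let $\pi_j$ be the nearest point projection to the image of $F_j$, and let $\Pi_j(\xi)$ be the orthogonal projection to its tangent space at $\pi_j(\xi)$.

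Let $\mathcal U$ be the $c$-neighborhood of the union of the images of the unit balls. On $\mathcal U$ put $\chi_j(\xi)=\chi(\xi_j)/\sum_i\chi(\xi_i)$, where $\chi\geq0$ is smooth and positive exactly on $(\vartheta(\frac12),\infty)$. Let $\Pi(\xi)$ be the spectral projection of $\sum\chi_j\Pi_j$ for the eigenvalues above $\frac12$. Define
\[
Y=\Big\{\xi\in\mathcal U:(1-\Pi(\xi))\sum_j\chi_j(\xi)(\xi-\pi_j\xi)=0\Big\},\qquad
\tilde g=\sum_j\chi_j\,r(q_j)^2(F_j^{-1}\pi_j)^*\tilde g_{M_j}.
\]

Along a sequence as in the statement, $X_x$ subconverges to a model $M$ and the net to a net in $M$. By Lemma~\ref{lem:model}, all $F_j$ with $q_j$ at bounded distance from $x$ converge smoothly to restrictions of one and the same map $F$. The equation for $Y$ thus converges to $\xi=\pi(\xi)$, with $\pi$ the projection to $F(M)$, which cuts out $F(M)$ transversally. By the implicit function theorem, $Y$ is a smooth $n$-manifold if $\eps_0$ is small, and it converges as claimed.

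To define $\iota$, take a locally finite Lipschitz partition of unity $\theta_l$ subordinate to balls $B(x_l,r(x_l)^2)$, and net points $q_{j(l)}$ nearest to $x_l$. Let $\iota(x)$ be the projection to $Y$ of $\sum_l\theta_l(x)F_{j(l)}(\phi_{j(l)}x_l)$. It converges to the identity. The coordinates of $\iota(x)$ that exceed $\vartheta(\frac12)$ locate $x$ up to distance $Cr(x)$. This gives properness and the claim on preimages.
\end{proof}

Let $\tilde d$ now denote the distance of $\tilde g$. Regarding $\rho$ as a function of the radius, define
\[
K\varphi(y)=\int_{X^\circ}K(y,x)\varphi(x)\,dx,\qquad
K(y,x)=\frac{\rho(\tilde d(y,\iota x)/r(x))}{\int\rho(\tilde d(y,\iota x')/r(x'))\,dx'}.
\]
The kernel is smooth in $y$ and vanishes for $\tilde d(y,\iota x)\geq2r(x)$. It satisfies $|\nabla_y^jK|\leq Cr^{-n-j}$ for $j\leq3$, and $K1=1$. In particular, $K$ increases local Lipschitz constants by at most a factor $C$.

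\subsection{The metric}

The metric $\tilde g$ is too coarse to see the bound $\scal_X\geq n(n-1)$. We refine it where $X$ is almost flat. Let $\delta(x)\leq\delta_0$ and work at scale one near $x$. By Lemma~\ref{lem:Y}, $\bar u:=Ku_x$ is a smooth chart on $B(\iota x,50)$. In the charts $u_x$ and $\bar u$,
\begin{equation}\label{eq:kernel}
\big|\partial_y^j\big(K(y,z)-\rho(y-z)\big)\big|\leq\Psi(\delta),\qquad j\leq3,
\end{equation}
where the kernel is taken with respect to $dz$. With $\gamma$ from Lemma~\ref{lem:chart}, define
\[
g_x:=\bar u^*(I+\rho*\gamma).
\]
This metric does not change if $u_x$ is composed with a Euclidean isometry.

\begin{lemma}\label{lem:local}
Let $\delta(x)\leq\delta_0$. At scale one near $x$, the following holds on $B(\iota x,3)$.
\begin{enumerate}
\item $\scal_{g_x}\geq c_\vartheta^{-1}\big(\rho_0*(1-V(u_x^{-1}(\cdot),1))\big)\circ\bar u-\Psi(\delta)D$.
\item If $d(x,x')\leq10$ and $\delta(x')\leq\delta_0$, then $\|g_{x'}-g_x\|_{C^2}\leq\Psi(\delta)D$.
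\item $\|g_x-\tilde g\|_{C^2}\leq CD+\Psi(\eps)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\|\rho*\gamma\|_{C^3}\leq CD$ and $D\leq\Psi(\delta)$. So (a) follows from Lemma~\ref{lem:chart}(c).

For (b), express the data $u',\gamma',\rho'$ of $x'$ at the scale of $x$. Write $u'\circ u_x^{-1}=\Theta=\id+\xi$ on $B(0,50)$. By Lemmas~\ref{lem:chart}(b) and~\ref{lem:rigid}, we may assume $\|\xi\|_{L^1}\leq CD$. As $\xi$ is Lipschitz, also $|\xi|\leq\Psi(\delta)$.

The Jacobian of the bi-Lipschitz map $\Theta$ has constant sign, and $\dist(d\Theta,O(n))\leq C(|\gamma|+|\gamma'\circ\Theta|)$. The rigidity estimate of Friesecke, James and M\"uller \cite[Theorem 3.1]{FJM} gives $Q\in O(n)$ with
\[
\|d\Theta-Q\|_{L^2}^2\leq C\|\dist(d\Theta,O(n))\|_{L^2}^2\leq\Psi(\delta)D.
\]
The Poincar\'e inequality and the bound on $\|\xi\|_{L^1}$ allow us to replace $Q$ by $I$. The identity $I+\gamma=\Theta^*(I+\gamma')$ now gives
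\[
\gamma=\gamma'\circ\Theta+d\xi+d\xi^{\mathsf T}+O_{L^1}(\Psi(\delta)D).
\]
By \eqref{eq:kernel}, $\bar u'\circ\bar u^{-1}=\id+K\xi=\id+\rho*\xi+O_{C^3}(\Psi(\delta)D)$. So in the chart $\bar u$,
\[
g_{x'}=I+\rho'*\gamma'+\rho*(d\xi+d\xi^{\mathsf T})+O_{C^2}(\Psi(\delta)D).
\]
A change of variables shows $\rho'*\gamma'-\rho*(\gamma'\circ\Theta)=O_{C^2}(\Psi(\delta)D)$. Together these prove (b).

For (c), it suffices to bound the difference by $CD$ in the limit along a sequence with $\eps\to0$. On the limit model, Lemma~\ref{lem:model2}(d) gives $\omega_{R_0}\leq CD$. Let $z$ be the chart from Lemma~\ref{lem:model2}(b). The limit $u$ of the charts $u_x$ satisfies Lemma~\ref{lem:chart}(b). By Lemma~\ref{lem:rigid}, we may assume $\|u-z\|_{L^1}\leq CD$. By Lemma~\ref{lem:model2}(b), the limit of $K$ differs from convolution with $\rho$ by $O(D)$ as an operator from $L^\infty$ to $C^3$. Hence $\bar u=z+O_{C^3}(D)$, and both $g_x$ and $\tilde g$ equal $I+O_{C^2}(D)$.
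\end{proof}

Let $\mathcal A=\{\delta>\delta_0\}$ and $\mathcal N=\bigcup_{a\in\mathcal A}B(a,3Tr(a))$. Put
\[
\zeta=K\zeta_0,\qquad\zeta_0(x)=\sup_{a\in\mathcal A}\min\Big\{1,\Big(2-\frac{d(x,a)}{Tr(a)}\Big)_+\Big\},
\]
with $\zeta_0=0$ if $\mathcal A$ is empty. At scale one, the first two derivatives of $\zeta$ are $O(1/T)$. Take a locally finite Borel partition of $X^\circ$ into sets $X_i\subset B(x_i,r(x_i))$ and define
\[
g:=\zeta\tilde g+(1-\zeta)\sum_i(K1_{X_i})\,g_{x_i}.
\]
For large $T$, only points $x_i\notin\mathcal A$ contribute where $\zeta<1$. By Lemma~\ref{lem:local}(c), $g$ and $\tilde g$ are uniformly equivalent. Set
\[
E(x)=Cr(x)^{-n}\int_{B(x,5r(x))}\big(n(n-1)-\sigma\big)+\Psi(\delta(x))\,\ell(x)^{-2}.
\]

\begin{lemma}\label{lem:spectral}
For suitable $\delta_0$, $T$, $\eps_0$, and suitable $C$ and $\Psi$ in the definition of $E$,
\[
\int_Y\tfrac1{4n}|\nabla\psi|^2+\big(\scal_g-n(n-1)+KE\big)\psi^2\geq0\qquad\text{for all }\psi\in C_c^\infty(Y).
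\]
\end{lemma}

\begin{proof}
The surplus of scalar curvature that we may spend is
\[
q(y)=c\,(1-\zeta(y))\int_{\{\tilde d(y,\iota x)<r(x)/4\}}\frac{P(x)}{r(x)^{n+2}}\,dx+\zeta(y)\,(\scal_{\tilde g}(y))_+.
\]
It satisfies $0\leq q\leq Cr^{-2}$. We claim that on $B(\iota x,2r(x))$
\begin{equation}\label{eq:pointwise}
\scal_g\geq n(n-1)-E(x)+q-\frac{\eta\,m(x)+\Psi(\eps_0)1_{\mathcal N}(x)}{r(x)^2},\qquad\eta=\Psi(\delta_0)+\frac CT.
\end{equation}
For $x\notin\mathcal N$ we have $\zeta=0$ there, and \eqref{eq:pointwise} follows from Lemma~\ref{lem:local}(a),(b) and \eqref{eq:split}. Let $x\in\mathcal N$ and work at scale one. Terms of size $O(k)$ are at most $\Psi(\eps_0)$, and $\scal_{\tilde g}\geq-\Psi(\eps_0)$. If two metrics at $C^2$-distance $\tau$ are interpolated by $\zeta$, the scalar curvature differs from the interpolated scalar curvatures by $O(\tau/T+\tau^2)$. By Lemma~\ref{lem:local}(b),(c), $\tau\leq CD+\Psi(\eps_0)$. This proves \eqref{eq:pointwise}.

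Next we show that $q$ dominates both error terms on average. At scale one near $x$,
\begin{equation}\label{eq:dominate}
m(x)\leq C\int_{B(\iota x,C)}q+\Psi(\eps_0)1_{\mathcal N}(x),\qquad
1_{\mathcal N}(x)\leq C(\delta_0)\int_{B(\iota x,C(T))}q.
\end{equation}
If $\zeta(\iota x)\leq\frac12$, then $\zeta\leq\frac34$ on $B(\iota x,C)$, and the first inequality follows from Fubini's theorem. Otherwise $x\in\mathcal N$ and $\zeta\geq\frac14$ on that ball. Then it follows from Lemma~\ref{lem:model2}(c),(a) on the nearby model.

For the second inequality, let $a\in\mathcal A$ satisfy $x\in B(a,3Tr(a))$. The model at $a$ has distance at least $\delta_0/2$ from $\R^n$. By compactness, it satisfies $\omega_t\geq c(\delta_0)$ for some $t=t(\delta_0)$. For large $T$ we have $\zeta=1$ on the ball appearing in Lemma~\ref{lem:model2}(a). This gives the second inequality when $\eps_0$ is small.

On a ball $B=B(\iota x,R)$ the geometry is bounded. The Poincar\'e inequality and $0\leq q\leq C$ give
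\[
\int_Bq\cdot\int_B\psi^2\leq C(R)\int_B\big(q\psi^2+|\nabla\psi|^2\big).
\]
Multiply \eqref{eq:pointwise} by $K(y,x)\psi(y)^2$ and integrate over $x$ and $y$. By \eqref{eq:dominate} and the last inequality, the final term of \eqref{eq:pointwise} contributes at most
\[
\big(C\eta+C(\delta_0,T)\Psi(\eps_0)\big)\int_Y\big(q\psi^2+|\nabla\psi|^2\big).
\]
We choose $\delta_0$, $T$ and $\eps_0$ in this order so that the factor is at most $\frac1{4n}$.
\end{proof}

\subsection{Global properties}

\begin{proof}[Proof of Theorem~\ref{thm:smoothing}]
At almost every point, $\sigma\to n(n-1)$ and $\delta\to0$ as the scale tends to zero. The functions $\sigma$ and $\ell^{-2}$ are locally bounded, uniformly in the scale. Apply dominated convergence, to the suprema over all smaller scales, on each member of a locally finite cover of $X^\circ$ by compact sets. We obtain scale functions $r_j$, tending to zero uniformly, with $\|E\|_{L^n}\to0$. Let $(Y_j,g_j)$ be the resulting manifolds and put
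\[
E_j=KE,\qquad f_j=Kf/|Kf|.
\]
We discard finitely many $j$ and often omit the index. Since $K$ is uniformly bounded on $L^n$, part (a) is Lemma~\ref{lem:spectral}.

(b) We have $\vol Y=\iint K\leq C\vol X$. Given $\psi$, let $\psi_i$ be its mean over $B(\iota q_i,r(q_i))$, for the net $\{q_i\}$ used above. Let $\bar\psi=\sum\theta_i\psi_i$, where $\theta_i$ is a partition of unity with $|\nabla\theta_i|\leq C/r$, supported in $B(q_i,r(q_i))$ and equal to $1$ on $B(q_i,cr(q_i))$. The scale-invariant Poincar\'e and Sobolev inequalities on the balls $B(\iota q_i,Cr(q_i))$ give
\[
\|\nabla\bar\psi\|_{L^2}\leq C\|\nabla\psi\|_{L^2},\qquad
\|\psi-a\|_{L^{2n/(n-2)}}\leq C\|\bar\psi-a\|_{L^{2n/(n-2)}}+C\|\nabla\psi\|_{L^2}.
\]
Now use the Sobolev inequality of $X$.

(c) The bound on $|df_j|$ is a property of $K$. Write
\[
\int_YF(|df_j|)=\int_X\int_YK(y,x)F(|df_j|(y))\,dy\,dx.
\]
The inner integral is bounded. At almost every $x$, the blow-up of $X$ is $\R^n$ and that of $f$ is the linear map $d_xf$. There $g_j$ converges to the Euclidean metric and $K$ to convolution with $\rho$. So the inner integral converges to $F(|d_xf|)$.

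(d) Choose $p$ outside the closed null set $f(Z\cup(X\setminus X^{\mathrm{reg}}))$. Since $f_j\circ\iota\to f$ uniformly, $f_j$ omits a neighborhood of $p$ outside a compact set, and $f_j\circ\iota$ has degree $\deg f$ over $p$. The set $\iota(X^\circ\setminus X^{\mathrm{reg}})$ is closed of dimension at most $n-2$, so it does not locally separate $Y$. The local degree of $\iota$ therefore extends to a section of the integral orientation sheaf of $Y$. Components on which this section is non-zero are orientable. By the product formula for degrees, $f_j$ has non-zero degree over $p$ on one of them.

(e) If $Z=\emptyset$, then $Y$ is compact and we take $G=1$. Otherwise fix $\theta\in(\frac1{1+\alpha},1)$. For each $l\geq1$, cover $Z$ by finitely many balls $B(z_i,t_i)$ with $z_i\in Z$ and $\sum t_i^{n-2-\theta}\leq2^{-l}$. Let $i$ range over all these covers. The smooth functions $d_i=K\,d(z_i,\cdot)$ are $C$-Lipschitz, and $\vol\{d_i\leq5t_i\}\leq Ct_i^n$. For each $l$, the corresponding sets $\{d_i\leq2t_i\}$ cover the complement of a compact subset of $Y$.

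Let $\Omega_i$ be the sublevel set of $d_i$ at a regular value in $[3t_i,4t_i]$. These sets form a locally finite family. Let $v_i\in W^{1,2}(Y)$ minimize $\int|\nabla v|^2+bv^2$ subject to $v=1$ on $\Omega_i$. Then $v_i$ is continuous, $0\leq v_i\leq1$, and $\Delta v_i=bv_i$ off $\Omega_i$. Varying in the direction $1-v_i$ and comparing with a cutoff of $d_i$, we get
\[
b\int v_i=\int|\nabla v_i|^2+bv_i^2\leq C(b)\,t_i^{n-2}.
\]
Take a smooth concave function $\chi$ that is the identity on $[0,\frac12]$ and constant on $[\frac34,1]$, and put
\[
G=1+\sum_it_i^{-\theta}\chi(v_i).
\]
The series converges in $L^1$, and hence locally smoothly by interior estimates. Concavity gives $\Delta G\leq bG$. Since $G\geq\frac12t_i^{-\theta}$ on $\Omega_i$, the function $G$ is proper. For every large $l$, a divergent path crosses one of the sets $\{2t_i\leq d_i\leq3t_i\}$ of the $l$-th cover. Its length for $G^{2+2\alpha}g$ is thus at least $ct_i^{1-\theta(1+\alpha)}$, which is unbounded.
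\end{proof}

\section{Proof of Main Theorem}\label{sec:proof}

Let $X$ be as in the Main Theorem. We first combine the previous sections into an inequality that also applies to small perturbations of $f$. Constants may now depend on $X$.

\begin{proposition}\label{prop:integral}
There is a constant $C_1$ with the following property. Let $f\colon X\to\sphere^n$ be Lipschitz of non-zero degree, let $0<t\leq1/C_1$, and suppose that $W:=\min\{t,\,n(n-1)-\Phi(|df|)\}$ is at least $-t$ almost everywhere. Then $\int_XW\leq C_1t^2$.
\end{proposition}

\begin{proof}
Suppose $\int W>C_1t^2$. Apply Theorem~\ref{thm:smoothing} and put
\[
W_j=\min\{t,\,n(n-1)-\Phi(|df_j|)\}-E_j-t^2.
\]
For large $j$, part (c) gives $\|W_j\|_{L^n}\leq Ct$ and $\int W_j\geq(C_1-C)t^2$. Write $\psi=a+(\psi-a)$ with $a$ as in part (b). If $C_1$ is large, H\"older's inequality gives
\[
\int W_j\psi^2\geq(C_1-C)t^2a^2-Ct\big(|a|\,\|\nabla\psi\|_{L^2}+\|\nabla\psi\|_{L^2}^2\big)\geq-\tfrac1{4n}\|\nabla\psi\|_{L^2}^2.
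\]
Fix such a $j$ and let $b=t^2/2$. Adding part (a), we obtain
\[
\int\tfrac1{2n}|\nabla\psi|^2+\big(\scal_{g_j}-\Phi(|df_j|)-2b\big)\psi^2\geq0.
\]

Take $G$ from part (e) with $\Delta G\leq\frac b{10}G$. For large $\Lambda$, the map $f_j$ omits a fixed neighborhood of $p$ on $\{G\geq e^\Lambda\}$. In stereographic coordinates from $p$, multiply $f_j$ by $\chi(\Lambda^{-1}\log G)$, where $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. The new map $f'$ is constant outside a compact set, has the same degree over $p$, and satisfies
\[
\Phi(|df'|)\leq\Phi(|df_j|)+C'\,1_{\{G\geq e^\Lambda\}}+C'\Lambda^{-2}|\nabla\log G|^2
\]
with $C'$ independent of $\Lambda$. The volume of $\{G\geq e^\Lambda\}$ tends to zero. By part (b) and \eqref{eq:Hardy}, for large $\Lambda$ the last two terms, integrated against $\psi^2$, are at most $\int\frac1{2n}|\nabla\psi|^2+b\psi^2$. Proposition~\ref{prop:degree} now contradicts part (d).
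\end{proof}

Let $f$ be $1$-Lipschitz of non-zero degree. Then $n(n-1)-\Phi(|df|)\geq0$. Dividing the inequality of Proposition~\ref{prop:integral} by $t$ and letting $t\to0$ shows that this function vanishes almost everywhere. So $|df|^2=n$, and $df$ is a linear isometry almost everywhere.

This does not yet exclude folds. Let $\xi\colon X\to\R^{n+1}$ be Lipschitz and $f_s=(f+s\xi)/|f+s\xi|$. Then
\[
|df_s|^2=n+2s\big(\langle df,d\xi\rangle-n\langle f,\xi\rangle\big)+O(s^2).
\]
Apply Proposition~\ref{prop:integral} to $f_s$, for both signs of $s$, with $t$ a large multiple of $|s|$. Since $\Phi'(\sqrt n)>0$, we get $\int\langle df,d\xi\rangle=n\int\langle f,\xi\rangle$. Thus $\Delta f=-nf$. As $df$ is isometric, the chain rule gives
\begin{equation}\label{eq:morphism}
\Delta(\varphi\circ f)=(\Delta\varphi)\circ f\qquad\text{for all }\varphi\in C^\infty(\sphere^n).
\end{equation}

Let $x$ range over a compact subset of $X\setminus S$, and put
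\[
\varrho=\dist_{\sphere^n}(f(x),f(\cdot)),\qquad w=d(x,\cdot)^2-\varrho^2\geq0.
\]
By \eqref{eq:morphism} and Laplacian comparison, $\Delta w\leq Ct^2$ and $\Delta\varrho^2\geq n$ on $B(x,t)$ for small $t$. So $w+Ct^2(t^2-\varrho^2)$ is non-negative and superharmonic there, with value $Ct^4$ at $x$. The weak Harnack inequality, which holds by volume doubling and the local Poincar\'e inequality \cite{KMS}, bounds the mean of $w$ over $B(x,t/4)$ by $Ct^4$. Since $w$ is $4t$-Lipschitz, $w\leq Ct^{2+2/(n+1)}$ on $B(x,t/8)$. Hence, locally uniformly on $X\setminus S$,
\[
\frac{\dist_{\sphere^n}(f(x),f(x'))}{d(x,x')}\to1\qquad\text{as }d(x,x')\to0.
\]
Thus $f$ is locally injective on $X\setminus S$ and preserves the lengths of curves there. Every tangent cone embeds isometrically in $\R^n$. Being $n$-dimensional and without boundary, it equals $\R^n$. So $X\setminus S$ is a manifold, and by invariance of domain $f$ is a local isometry on it.

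The compact set $f(S)$ has dimension at most $n-3$. Its complement $U\subset\sphere^n$ is therefore simply connected, and the path metric of $U$ is the round distance. The set $f^{-1}(U)$ arises from the connected Riemannian manifold $X\setminus S$ by removing a closed set of dimension at most $n-3$. So it is connected, and it is dense in $X$. The map $f^{-1}(U)\to U$ is a proper local isometry, hence a covering, hence a homeomorphism. Its inverse preserves lengths and is therefore $1$-Lipschitz. By density, $f\colon X\to\sphere^n$ is an isometry. This proves the Main Theorem. \qed

\begin{proof}[Proof of Corollary~\ref{cor:torus}]
Otherwise we may rescale so that $\scal_X\geq n(n-1)$ almost everywhere. Pull back the covering of the torus given by multiplication with a large integer. Some component of the resulting finite cover of $X$ maps to the torus with non-zero degree and arbitrarily small Lipschitz constant. Composing with a fixed map of degree one to $\sphere^n$ gives a $\frac12$-Lipschitz map of non-zero degree, contrary to the Main Theorem.
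\end{proof}

\begin{thebibliography}{99}

\bibitem{Baer} C.~B\"ar, \emph{Dirac eigenvalues and the hyperspherical radius}, arXiv:2407.21704.

\bibitem{BZ} Y.~Bi and J.~Zhu, \emph{Positive scalar curvature obstructions via singular dimension descent}, arXiv:2606.20528.

\bibitem{BW} S.~Brendle and Y.~Wang, \emph{A dimension descent scheme for the positive mass theorem in arbitrary dimension}, preprint, 2026.

\bibitem{BGP} Yu.~Burago, M.~Gromov and G.~Perelman, \emph{A.~D.~Alexandrov spaces with curvature bounded below}, Russian Math. Surveys \textbf{47} (1992), no.~2, 1--58.

\bibitem{CHS} S.~Cecchini, B.~Hanke and T.~Schick, \emph{Lipschitz rigidity for scalar curvature}, J. Eur. Math. Soc. \textbf{28} (2026), 2549--2579.

\bibitem{CHSS} S.~Cecchini, B.~Hanke, T.~Schick and L.~Sch\"onlinner, \emph{Abstract cone operators and Lipschitz rigidity for scalar curvature on singular manifolds}, arXiv:2505.14054.

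\bibitem{CZ} S.~Cecchini and R.~Zeidler, \emph{Scalar and mean curvature comparison via the Dirac operator}, Geom. Topol. \textbf{28} (2024), 1167--1212.

\bibitem{CC} J.~Cheeger and T.~Colding, \emph{On the structure of spaces with Ricci curvature bounded below.~I}, J. Differential Geom. \textbf{46} (1997), 406--480.

\bibitem{CLZ} J.~Chu, M.-C.~Lee and J.~Zhu, \emph{Llarull's theorem on punctured sphere with $L^\infty$ metric}, arXiv:2405.19724.

\bibitem{FMN} C.~Fefferman, S.~Mitter and H.~Narayanan, \emph{Testing the manifold hypothesis}, J. Amer. Math. Soc. \textbf{29} (2016), 983--1049.

\bibitem{FCS} D.~Fischer-Colbrie and R.~Schoen, \emph{The structure of complete stable minimal surfaces in 3-manifolds of nonnegative scalar curvature}, Comm. Pure Appl. Math. \textbf{33} (1980), 199--211.

\bibitem{FJM} G.~Friesecke, R.~James and S.~M\"uller, \emph{A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity}, Comm. Pure Appl. Math. \textbf{55} (2002), 1461--1506.

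\bibitem{Gro101} M.~Gromov, \emph{101 questions and problems around scalar curvature}, preprint, 2017.

\bibitem{Gro4} M.~Gromov, \emph{Four lectures on scalar curvature}, Perspectives in Scalar Curvature, Vol.~1, World Scientific, 2023, 1--514.

\bibitem{Huber} A.~Huber, \emph{Vollst\"andige konforme Metriken und isolierte Singularit\"aten subharmonischer Funktionen}, Comment. Math. Helv. \textbf{41} (1966/67), 105--136.

\bibitem{Kap} V.~Kapovitch, \emph{Perelman's stability theorem}, Surv. Differ. Geom. \textbf{11} (2007), 103--136.

\bibitem{KLP} V.~Kapovitch, A.~Lytchak and A.~Petrunin, \emph{Metric-measure boundary and geodesic flow on Alexandrov spaces}, J. Eur. Math. Soc. \textbf{23} (2021), 29--62.

\bibitem{KMS} K.~Kuwae, Y.~Machigashira and T.~Shioya, \emph{Sobolev spaces, Laplacian, and heat kernel on Alexandrov spaces}, Math. Z. \textbf{238} (2001), 269--316.

\bibitem{KS} K.~Kuwae and T.~Shioya, \emph{Laplacian comparison for Alexandrov spaces}, arXiv:0709.0788.

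\bibitem{LT} M.-C.~Lee and L.-F.~Tam, \emph{Rigidity of Lipschitz map using harmonic map heat flow}, arXiv:2207.11017.

\bibitem{Llarull} M.~Llarull, \emph{Sharp estimates and the Dirac operator}, Math. Ann. \textbf{310} (1998), 55--71.

\bibitem{OS} Y.~Otsu and T.~Shioya, \emph{The Riemannian structure of Alexandrov spaces}, J. Differential Geom. \textbf{39} (1994), 629--658.

\bibitem{Res} Yu.~G.~Reshetnyak, \emph{Two-dimensional manifolds of bounded curvature}, Geometry IV, Encyclopaedia Math. Sci. \textbf{70}, Springer, 1993, 3--163.

\bibitem{SY} R.~Schoen and S.-T.~Yau, \emph{Proof of the positive mass theorem.~II}, Comm. Math. Phys. \textbf{79} (1981), 231--260.

\bibitem{Sch} L.~Sch\"onlinner, \emph{Lipschitz rigidity for scalar curvature on singular manifolds in odd dimensions}, arXiv:2605.00151.

\bibitem{Tro} M.~Troyanov, \emph{On Alexandrov's surfaces with bounded integral curvature}, arXiv:2201.03354.

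\bibitem{WWXZ} G.~Wang, J.~Wang, Z.~Xie and B.~Zhu, \emph{Scalar-mean rigidity theorem and Llarull's theorem for nonspin manifolds}, arXiv:2609.15907.

\bibitem{WWX} J.~Wang, J.~Wang and Z.~Xie, \emph{$L^\infty$-metrics on tori and Schoen's conjecture}, arXiv:2606.21325.

\bibitem{WX} J.~Wang and Z.~Xie, \emph{Scalar curvature rigidity of spheres with subsets removed and $L^\infty$ metrics}, arXiv:2407.21312.

\end{thebibliography}

\end{document}
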